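\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,tikz,hyperref}
\usepackage[shortlabels]{enumitem}

\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[lem]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\mT}{\mathcal T}
\newcommand{\mS}{\mathcal S}
\newcommand{\mB}{\mathcal B}
\newcommand{\mW}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\newcommand{\from}{\colon}

\begin{document}

\title{Minimal stretch factors of pseudo-Anosov maps\\ with many punctures}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every genus $g\geq2$ and all sufficiently large $n$, we find the exact minimal stretch factor of a pseudo-Anosov map of the surface of genus $g$ with $n$ punctures. We also show that the minimizers are principal precisely when $n$ is coprime to $g-1$.
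\end{abstract}

\section{Introduction}

Let $S_{g,n}$ be the closed oriented surface of genus $g$ with $n$ marked points, or punctures. A pseudo-Anosov homeomorphism of $S_{g,n}$ expands one measured foliation and contracts another by a number $\lambda>1$, its stretch factor. For $n\geq1$ this is also the stretch factor of the induced element of $\mathrm{Out}(F_{2g+n-1})$. Write $\delta_{g,n}$ for the least stretch factor on $S_{g,n}$. Our homeomorphisms preserve orientation and may permute the punctures.

Andrew, Hillen, Lyman and Pfaff \cite{AHLP} found the least stretch factor of a fully irreducible element of $\mathrm{Out}(F_3)$, and showed that a principal element attains it. Their work follows an older problem about surfaces: what is $\delta_{g,n}$, and which maps attain it? We solve this problem in every genus $g\geq2$, once there are enough punctures.

\begin{thmx}\label{t:minimal}
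For each $g\geq2$ there is an $n_0(g)$ such that the following holds for $n\geq n_0(g)$. Let $d$ be the largest divisor of $g-1$ that is coprime to $n$. Then $\delta_{g,n}$ is the unique real root greater than $1$ of
\begin{equation}\label{poly}
(x^d-1)(x^n-1)(x^{n+2g-2+d}+1)=2x^{n+g-1+d}.
\end{equation}
\end{thmx}

For example, $\delta_{2,n}$ is the largest real root of $(x-1)(x^n-1)(x^{n+3}+1)=2x^{n+2}$ for all large $n$. In general, \eqref{poly} gives $d\,\delta_{g,n}^n\log\delta_{g,n}\to2$ as $n\to\infty$, and hence
\begin{equation}\label{asymp}
n\log\delta_{g,n}=\log n-\log\log n+\log(2/d)+o(1).
\end{equation}

Exact values of $\delta_{g,n}$ are known for a few small surfaces; see for instance \cite{CH,LT}. Tsang and Zeng \cite{TZ} determined $\delta_{0,n}$ for large $n$. Hironaka and Tsang \cite{HT} proved a sharp bound for maps with at least two puncture orbits whose singularities are all punctures. To our knowledge, $\delta_{g,n}$ was not known for any infinite family of surfaces of positive genus; compare the discussion in \cite[\S10]{HLW}.

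The asymptotic study of $\delta_{g,n}$ began with Penner \cite{Pen}; see also \cite{Val,Yaz}. For fixed $g\geq2$, Tsai \cite{Tsai} proved that $n\log\delta_{g,n}/\log n$ stays between two positive constants. Kin and Takasawa \cite{KT} showed that its limit superior is at most $2$ for infinitely many $g$, and asked whether the limit exists and what it is. By \eqref{asymp}, the limit is $1$ in every genus $g\geq2$.

A pseudo-Anosov map is \emph{principal} if its punctures are $1$-pronged and its other singularities are $3$-pronged.

\begin{thmx}\label{t:principal}
Let $g$, $n$ and $d$ be as in Theorem~\ref{t:minimal}. A pseudo-Anosov map of $S_{g,n}$ with stretch factor $\delta_{g,n}$ has exactly three orbits of singularities: the $n$ punctures, each with one prong; $n+2g-2+d$ points with three prongs; and $d$ points with $1+(2g-2)/d$ prongs. In particular, it is principal if and only if $\gcd(n,g-1)=1$.
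\end{thmx}

The lower bound comes from a rigidity statement for all maps that are close to minimal.

\begin{thmx}\label{t:rigid}
Fix $g\geq2$ and let $n$ be sufficiently large. Suppose $f$ is a pseudo-Anosov map of $S_{g,n}$ whose stretch factor satisfies $\lambda^n\log\lambda\leq3$. Then there are positive integers $d,e,q$, bounded in terms of $g$, such that the following hold with $k=dq$ and $\ell=d\gcd(e,q)$.
\begin{enumerate}[(a)]
\item We have $2g-2=k-\ell$. The integer $d$ divides $g-1$ and is coprime to $n$.
\item There is an $f$-orbit of $\ell$ points with $k/\ell$ prongs each. The singularities outside it form one orbit of $m$ one-pronged points and one orbit of $m+k$ three-pronged points, where $m\in\{n,n-\ell\}$.
\item There are multiples $j_0,\dots,j_{eq-1}$ of $d$, which sum to zero and are distinct if $e=1$, such that
\[
(\lambda^k-1)(\lambda^m-1)(1+\lambda^{-m-k})=2\sum_{i=0}^{eq-1}\lambda^{j_i}.
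\]
\end{enumerate}
\end{thmx}

Our tool is an explicit flat surface that we call a \emph{tube}: a union of infinite annuli carrying an affine map which shifts a row of punctures along them. We build the minimizers by closing up a tube, and we prove that every nearly minimal map contains one.

Several ingredients come from elsewhere. The use of Lefschetz numbers to find a short periodic orbit is due to Tsai \cite{Tsai}. We cut the surface into rectangles in the manner of Veech \cite{Vee}. The principle that a map with small stretch factor mostly shifts long runs of rectangles or edges underlies \cite{FLM} and \cite{AKR}. Finally, setting $g=1$ in \eqref{poly} gives the polynomials of the fibers of the Whitehead link, whose small stretch factors were studied in \cite{KKT}.

We do not compute $n_0(g)$, and our argument says nothing about $\delta_{g,0}$.

\subsection*{Structure of the paper}
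After the background in \S\ref{s:background}, we define tubes in \S\ref{s:tubes} and construct the minimizing maps in \S\ref{s:example}. A counting argument in \S\ref{s:counting} prepares for the proof of Theorem~\ref{t:rigid} in \S\ref{s:rigid}. Theorems~\ref{t:minimal} and~\ref{t:principal} are deduced in \S\ref{s:minimal}.

\section{Background}\label{s:background}

The genus $g\geq2$ is fixed and $n$ is large. The symbols $O(\cdot)$, $o(\cdot)$ and $\asymp$ refer to $n\to\infty$, with bounds depending only on $g$. We always write $\eps=\log\lambda$. A general reference for this section is \cite{FLP}.

\subsection{Flat structures}

Let $S$ be the closed surface underlying $S_{g,n}$. A homeomorphism $f$ of $S_{g,n}$ is \emph{pseudo-Anosov} if $S$ has a flat cone metric, with well-defined horizontal and vertical directions, in which $f$ has derivative $\pm\mathrm{diag}(\lambda,\lambda^{-1})$. A point of cone angle $p\pi$ is \emph{$p$-pronged}, and \emph{singular} if $p\neq2$. Every $1$-pronged point is required to be a puncture. We are free to rescale horizontal lengths. The Gauss--Bonnet formula reads
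\begin{equation}\label{GB}
\sum_{x\in S}(2-p(x))=4-4g.
\end{equation}

A \emph{bigon}, respectively a \emph{quadrilateral}, is a flat disk bounded by two, respectively four, alternately horizontal and vertical segments meeting at right angles. The sum of $2-p(x)$ over its interior is $1$, respectively $0$. So every bigon contains a $1$-pronged point, as does every quadrilateral that is not a rectangle. If a quadrilateral contains exactly one $1$-pronged point, then it contains exactly one other singular point, which is $3$-pronged.

\subsection{Separatrices}

A \emph{separatrix} is a horizontal or vertical ray issuing from a periodic point, its \emph{base}. Singular points are periodic. A separatrix meets no periodic point after leaving its base, and it is dense in $S$. The \emph{position} of a point on a horizontal separatrix is its distance from the base along the separatrix. We picture horizontal separatrices pointing to the right, so that each has an \emph{upper} and a \emph{lower} side. The map $f$ takes upper sides to upper sides and multiplies positions by $\lambda$.

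If a power of $f$ fixes a $p$-pronged point, it fixes either all or none of the separatrices there. The fixed point index is $1-p$ in the first case and $1$ in the second.

\section{Tubes \& spirals}\label{s:tubes}

\subsection{Tubes}

\begin{df}[Tube]\label{d:tube}
Fix $\lambda>1$, integers $k\geq1$ and $s$, and positive numbers $\tau,h_r,h_t$. Define $h_l$ by $h_l+h_t=\lambda^k(h_r+h_t)$. Take horizontal copies $U_i$ of $(0,\infty)$, indexed by $i\in\ZZ/k$ and called \emph{strands}. For each $j\in\ZZ$ attach two \emph{pieces of index $j$}.
\begin{itemize}
\item The rectangle $R_j$ has height $\lambda^{-j}(h_r+h_t)$. Its top is $[\lambda^j,\lambda^{j+k}]\subset U_{j+s}$, and its bottom is $[\lambda^j+\lambda^j\tau,\ \lambda^{j+k}+\lambda^j\tau]\subset U_j$.
\item The \emph{fold} $L_j$ is a rectangle of height $\lambda^{-j}(h_l+h_r)/2$ with bottom $[\lambda^j+\lambda^{j-k}\tau,\ \lambda^j+\lambda^j\tau]\subset U_j$. Its top is folded in half at the midpoint $\pi_j$, so that its two vertical sides become one segment.
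\end{itemize}
Zip this segment, the right side of $R_{j-k}$ and the left side of $R_j$ together into a tripod with center $\sigma_j$. The \emph{left}, \emph{right} and \emph{top legs} of the tripod have lengths $\lambda^{-j}h_l$, $\lambda^{-j}h_r$ and $\lambda^{-j}h_t$. The resulting flat surface $\mT$ is a \emph{tube}.
\end{df}

\begin{figure}[h]
\begin{tikzpicture}[scale=.8]
\draw[thick,->] (-.5,0)--(11,0) node[right]{$U_0$};
\draw[thick,->] (-.5,2.4)--(11,2.4) node[right]{$U_s$};
\foreach \x/\lab in {2.5/0,8/k}{
 \draw (\x,2.4)--(\x,1.5);
 \draw (\x,1.5) to[out=-150,in=90] (\x-.9,0);
 \draw (\x,1.5) to[out=-30,in=90] (\x+.9,0);
 \draw (\x,0)--(\x,.5);
 \fill (\x,1.5) circle (2pt) node[above right]{$\sigma_{\lab}$};
 \fill (\x,.5) circle (2pt) node[above]{$\pi_{\lab}$};}
\node at (.3,1.2){$R_{-k}$};
\node at (5.25,1.2){$R_0$};
\node at (10.2,1.2){$R_k$};
\end{tikzpicture}
\caption{The band $\mB_0$. The thin lines are vertical in the flat structure.}
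\end{figure}

The points $\pi_j$ are $1$-pronged and the points $\sigma_j$ are $3$-pronged. The strands cut $\mT$ into $k$ open \emph{bands} $\mB_i$, where $\mB_i$ lies between $U_i$ and $U_{i+s}$. Put
\[
d=\gcd(s,k),\qquad q=k/d,\qquad \bar s=s/d.
\]
Then $\mT$ consists of $d$ open annuli, one for each residue of the indices modulo $d$. Raising all indices by one defines a homeomorphism $F\from\mT\to\mT$ with derivative $\pm\mathrm{diag}(\lambda,\lambda^{-1})$.

Let $D$ be the map that sends a point inside the top of $R_j$ straight down to the bottom. It commutes with $F$, lowers the index of the strand by $s$, adds $\lambda^j\tau$ to the position, and preserves order along strands. A descending vertical ray never enters a fold. An ascending ray that enters a fold and misses $\pi_j$ comes out descending.

\subsection{Spirals}

A \emph{spiral} is a nonsingular vertical leaf $V\subset\mT$ whose stabilizer in $\langle F\rangle$ is exactly $\langle F^k\rangle$. A leaf passes through at most one fold, so a spiral passes through none. Hence there is a $\Delta\geq1$ with $F^k=D^\Delta$ on the points where $V$ crosses strands. Since $k$ divides $\Delta s$, we can write $\Delta=eq$.

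Let $Z$ be the set of points where the $F$-translates of $V$ cross strands. The top leg of $\sigma_0$ ends at position $1$ on $U_s$. Let $z^-$ and $z^+$ be the nearest points of $Z$ on either side of this end, at positions $1-\alpha$ and $1+\beta$. Let $V^\pm$ be the leaves through them, and $\mS_0$ the open \emph{strip} between these leaves. The $k$ translates of $V$ cut $\mT$ into the strips $\mS_j=F^j\mS_0$. Finally, let $R_{j_0},R_{j_1},\dots$ be the rectangles crossed on descending from $z^+$, so that $j_0=0$.

\begin{lem}\label{l:spiral}
Suppose $\mT$ has a spiral. Then the following hold.
\begin{enumerate}[(a)]
\item If $y\equiv is\pmod k$, then $D^iF^y$ moves each point of $Z$ outward along its strand by $i+y\Delta/k$ places. If $q$ is even, so is $e$.
\item We have $V^-=F^yV^+$ for an integer $y$ with $\gcd(y+s,k)=d\gcd(e,q)$.
\item The integers $j_0,\dots,j_{\Delta-1}$ satisfy $j_i\equiv-is\pmod k$ and $|j_i|<k$, and their sum is zero.
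\item The strip $\mS_0$ contains $\sigma_j$ and $L_j$ exactly when $k$ divides $j$. Moreover,
\[
\alpha+\beta=\lambda^{-k}\tau,\qquad (\lambda^k-1)(1+\beta)=\tau\sum_{i=0}^{\Delta-1}\lambda^{j_i}.
\]
\item A nonsingular descending ray in $\mS_0$ keeps a constant horizontal distance from one of $V^\pm$, with no singular point in between. The rays prolonging the left and right legs of $\sigma_0$ do so at distance $\alpha$ from $V^-$ and at distance $\beta$ from $V^+$, respectively.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Let $(i,y)\in\ZZ^2$ act on $Z$ as $D^iF^y$. The action is transitive, with stabilizer generated by $(\Delta,-k)$. The subgroup $H$ preserving the strands has basis $(1,s),(0,k)$. It acts transitively by translations on the ordered set $Z\cap U_s\cong\ZZ$. This gives an epimorphism $H\to\ZZ$ whose kernel is generated by
\[
(\Delta,-k)=\Delta(1,s)-(1+e\bar s)(0,k).
\]
So $\gcd(\Delta,1+e\bar s)=1$, and the epimorphism is $(i,y)\mapsto i+y\Delta/k$. If $q$ is even, then $\bar s$ and $1+e\bar s$ are both odd, so $e$ is even.

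(b) Write $z^-=D^iF^yz^+$, where $y\equiv is\pmod k$. By (a), $i(1+e\bar s)\equiv-1\pmod\Delta$. So $i$ is coprime to $q$, and $1+i\equiv-ie\bar s\pmod q$. Thus $\gcd(y+s,k)=d\gcd(1+i,q)=d\gcd(e,q)$.

(c) The congruence records the strand containing $D^iz^+$. The points $F^{-j_i}D^iz^+$ with $0\leq i<\Delta$ are the $\Delta$ points of $Z$ on the top of $R_0$, of which $z^+$ is the first. By (a), the numbers $i-j_i\Delta/k$ are therefore a permutation of $0,\dots,\Delta-1$. The other two claims follow.

(d) The group $\ZZ^2/\langle(\Delta,-k)\rangle$ acts simply transitively on the gaps between neighboring points of $Z$. The top leg of $\sigma_j$ ends in the gap $F^j[z^-,z^+]$. So the gap $[D^iz^-,D^iz^+]$ contains the end of this leg exactly when $(i,j)$ is a multiple of $(\Delta,k)$. This proves the first claim.

In $\Delta$ steps of descent, the gap $[z^-,z^+]$ therefore grows only by the width $(1-\lambda^{-k})\tau$ of $L_0$. Since $D^\Delta=F^k$ on $Z$, its length is multiplied by $\lambda^k$. This gives the first equation. The second says that $D^\Delta z^+$ and $F^kz^+$ have the same position.

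(e) For $j\in k\ZZ$, the top leg of $\sigma_j$ is at distance $\lambda^j\alpha$ from $V^-$ and $\lambda^j\beta$ from $V^+$. These distances increase with $j$. So a ray that passes to one side of one of these tripods passes to the same side of all later ones.
\end{proof}

\section{The minimizing map}\label{s:example}

Put $k=2g-2+d$. For $x=\exp\eps$, equation \eqref{poly} is equivalent to
\begin{equation}\label{sinh}
4\sinh\frac{d\eps}{2}\,\sinh\frac{n\eps}{2}\,\cosh\frac{(n+k)\eps}{2}=1 .
\end{equation}
So \eqref{poly} has a unique real root $\lambda>1$. As $n\to\infty$ we have $\eps\to0$ and $d\eps\lambda^n\to2$.

\begin{prop}\label{p:example}
Let $d$ divide $g-1$, and let $n$ be large and coprime to $d$. Then the root $\lambda>1$ of \eqref{poly} is the stretch factor of a pseudo-Anosov map of $S_{g,n}$.
\end{prop}

\begin{proof}
The integer $q=k/d$ is odd. Put $N=n+k$, and let $\mT$ be the tube with
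\[
s=d,\qquad \tau=\frac2{\lambda^n-1},\qquad h_r=\frac{1+\lambda^{-n}}2,\qquad h_t=\frac{1-\lambda^{-n}}2 .
\]
Equation \eqref{poly} can be rewritten as
\begin{equation}\label{closing}
(\lambda^k-1)(1+\lambda^{-N})=\tau\Sigma,\qquad\text{where}\quad \Sigma=\sum_{|i|<q/2}\lambda^{di}=\lambda^{1-g}\,\frac{\lambda^k-1}{\lambda^d-1}.
\end{equation}
We find a spiral, show that its strips are isometric to the bands, and use the isometry to close up the tube.

\smallskip
\emph{Step 1: a spiral.} Let $z\in U_s$ have position $1+\lambda^{-N}$. We have $\tau\sim d\eps$ and $\lambda^{-N}\sim d\eps/2$. By induction, $D^iz$ has position $\lambda^{d(i+1/2)+o(1)}$ for $0\leq i\leq q$. So the rectangle below $D^iz$ has index $-di$ if $0\leq i<q/2$, and $d(q-i)$ if $q/2<i<q$. Thus $D^q$ adds $\tau\Sigma$ to the position of $z$, and $D^qz=F^kz$ by \eqref{closing}.

Suppose $F^yz=D^iz$ with $0\leq i<q$. Comparing positions gives $y=di$, and comparing strands gives $y\equiv-di\pmod k$. As $q$ is odd, $i=0$. So the leaf through $z$ is a spiral, with $e=1$. By Lemma~\ref{l:spiral}(a), the point of $Z$ preceding $z$ has position $\lambda^{-d/2+o(1)}<1$. Hence $z=z^+$, and Lemma~\ref{l:spiral}(d) gives
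\[
\beta=\lambda^{-N},\qquad \alpha=\lambda^{-k}\tau-\lambda^{-N}=\lambda^{-N}(1+\tau).
\]

\emph{Step 2: strips are bands.} Since $h_r+h_t=1$, the ray descending from $z^+$ has total length
\[
\sum_{i\geq0}\lambda^{-j_i}=\frac{\Sigma}{1-\lambda^{-k}}=(\lambda^N+1)h_t .
\]
The ray descending from $z^-$ crosses the same rectangles, except that $R_{j-k}$ replaces $R_j$ for $j=0,k,2k,\dots$. So it is longer by $\lambda^k$. Subtracting $h_t$, we see that the rays from $\sigma_0$ along its right and left legs have total lengths $\lambda^Nh_t$ and $\lambda^Nh_t+\lambda^k=\lambda^Nh_r$.

Cut $\mS_0$ along the vertical rays from its $3$-pronged points. By Lemma~\ref{l:spiral}(e), every remaining leaf meets a fold, because the width of the strip tends to zero as one ascends. Consider the leaves through $L_0$. Below $L_0$ they occupy the distances from $\alpha$ to $\alpha+(\lambda^k-1)(\alpha+\beta)$, measured from $V^-$. The top leg of $\sigma_k$ is at distance $\lambda^k\alpha$, and $\alpha>\beta$. So these leaves fall into two families.
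\begin{itemize}
\item The outer leaves pass $\sigma_k$ once on each side. They form a rectangle of width $(\lambda^k-1)\beta$. One side consists of the left and right rays of $\sigma_0$, and the other of the top and right rays of $\sigma_k$.
\item The inner leaves form a fold about $\pi_0$ of width $(\lambda^k-1)(\alpha-\beta)$. It is bounded by the top and left rays of $\sigma_k$.
\end{itemize}
Rename the right, left and top rays of $\sigma_j$ as the top, right and left legs of $\sigma_{j-N}$, respectively. This preserves their cyclic order. The two families then have exactly the dimensions and gluings of $R_{-N}$ and $L_{k-N}$; the length of the third leg is forced by the height of the rectangle. We obtain an orientation-preserving isometry
\[
\psi\from\bigsqcup_j\mS_j\longrightarrow\bigsqcup_j\mB_j
\]
which preserves the horizontal direction and commutes with $F$. It sends $\mS_j$ to $\mB_{j-N}$, $\sigma_j$ to $\sigma_{j-N}$, and $\pi_j$ to $\pi_{j-n}$. Positions decrease as one ascends toward a fold, so $\psi$ takes pieces of index at most $j$ into pieces of index at most $j-n+O(1)$.

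\smallskip
\emph{Step 3: closing up.} Take a second copy $\mT'$ of $\mT$, and identify its strips with the bands of $\mT$ by $\psi$. Each band is now bordered by two strands of $\mT$ and two spirals of $\mT'$. For $\mS_0=\mB_{-N}$, the leaf $V^-$ and the strand $U_{-N}$ meet in a missing right-angled corner, as do $V^+$ and $U_{s-N}$. Let $y$ be as in Lemma~\ref{l:spiral}(b). Turning through two consecutive corners leads from $U_j$ to $U_{j+y+s}$. So the $2k$ corners form $\gcd(y+s,k)=d$ cycles. Fill in each cycle with a $q$-pronged point, and call the result $\mW$. The map $F$ acts on $\mW$.

The quotient of a component of $\mT$ by $F^d$ is a torus. So we can choose a simple closed curve $c_0$ around that component which misses the singular points and is disjoint from $F^dc_0$. The combinatorics of $\mT$ does not depend on $n$, so we may take $c_0$ to meet only pieces of index $O(1)$. Put $c_j=F^jc_0$, and let $c_j'$ be its copy in $\mT'$.

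Remove from $\mW$ the parts of $\mT$ on the high-index side of $c_0,\dots,c_{d-1}$, and the parts of $\mT'$ on the low-index side of $c_0',\dots,c_{d-1}'$. By the last sentence of Step 2, these have disjoint closures for large $n$. What remains is compact: by Lemma~\ref{l:spiral}(e), it lies in finitely many pieces of $\mT'$ together with one rectangle at each corner. Glue $c_j$ to $c_j'$ by the identity to get a closed oriented flat surface $S$. It is connected because $\gcd(N,d)=1$. It has $n$ one-pronged points $\pi_j$, $N$ three-pronged points $\sigma_j$, and $d$ further points with $q$ prongs. By \eqref{GB}, its genus is $g$.

The map $F$ carries $S$ to the surface built in the same way from $c_1,\dots,c_d$. That surface differs from $S$ by adding the annulus between $c_0$ and $c_d$ and removing its copy between $c_0'$ and $c_d'$. So after gluing, the two are the same flat surface. Hence $F$ induces a pseudo-Anosov map of $S$, punctured at its $n$ one-pronged points, with stretch factor $\lambda$.
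\end{proof}

\section{Counting vertical arcs}\label{s:counting}

In this section and the next, $f$ is a pseudo-Anosov map of $S_{g,n}$ with
\begin{equation}\label{short}
\eps\lambda^n\leq3 .
\end{equation}
In particular $\eps=o(1)$.

\subsection{Lobes \& bridges}

The map $f$ is $\lambda$-Lipschitz, so its eigenvalues on $H_1(S)$ have modulus at most $\lambda$. Only finitely many monic integer polynomials of degree $2g$ have all roots of modulus at most $2$. By Kronecker's theorem, for large $n$ the eigenvalues are therefore $M$th roots of unity, for some $M$ depending only on $g$. The Lefschetz number of $f^M$ is then $2-2g<0$, so $f^M$ fixes a horizontal separatrix.

Choose $\nu\in\{1,2\}$ distinct $f$-orbits of horizontal separatrices fixed by $f^M$. Let $U(u)$ be the union of their initial segments of length $u$, and put $U=U(1)$. This is a forest, and $f^{-1}(U)\subset U$. Cutting along it gives a surface $S_U$ whose boundary consists of $O(1)$ upper and lower \emph{sides}. When we discuss a side, $k$ denotes the period of its separatrix. A point is \emph{below} $p$ if its position is less than $p$.

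An \emph{arc} is a nonsingular vertical segment that meets $U$ exactly in its two ends, at positions in $(0,1)$. All but finitely many points of a side are ends of arcs. The exceptions are \emph{cut points}: the vertical ray from such a point first meets a singular point, a base or a tip of $U$. The cut points divide the sides into intervals. These are joined in pairs by rectangles foliated by arcs, which we call \emph{boxes}.

A bigon or quadrilateral \emph{in $S_U$} is required to have arcs as its vertical edges, and each horizontal edge inside one side. We use two facts repeatedly.
\begin{itemize}
\item If $j\geq0$ and both ends of an arc are below $\lambda^{-j}$, then $f^j$ takes it to an arc.
\item If $j\in\ZZ$ and $f^j$ takes the vertical edges of a bigon or quadrilateral in $S_U$ to arcs, then the image is again a bigon or quadrilateral in $S_U$. Indeed, the image contains no base of $U$, and $U$ cannot enter it.
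\end{itemize}

A \emph{lobe} is an arc that cuts off a bigon in $S_U$ whose horizontal edge $[p,p']$ satisfies $p'<\lambda^kp$. Every other arc is a \emph{bridge}. Two arcs are \emph{parallel} if they are equal or cobound a quadrilateral in $S_U$.

\begin{lem}\label{l:classes}
If a bridge cuts off a bigon in $S_U$, then the horizontal edge of the bigon contains the position $\lambda^{-k}$. The bridges fall into $O(1)$ parallel classes.
\end{lem}

\begin{proof}
Let the edge be $[p,p']$, so that $p\leq\lambda^{-k}p'<\lambda^{-k}$. If $p'<\lambda^{-k}$, the image of the bridge under $f^k$ would be an arc with one end in $(p,p']$ and the other beyond $p'$. This is impossible, since distinct arcs are disjoint in $S_U$. So the bridges cutting off bigons from a given side are nested, and hence parallel. The other bridges are disjoint essential arcs in a surface with bounded topology and boundedly many corners, so they fall into boundedly many classes.
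\end{proof}

\subsection{Samples}

On each side, let $p^*$ be the supremum of the ends of bridges below $\lambda^{-2k}$, with $p^*=0$ if there are none. Choose $p_0>0$ so that no $\lambda^{kj}p_0$ is a cut point. If $p^*>0$, choose it to be the end of a bridge in $(\lambda^{-k}p^*,p^*]$. This is possible because the ends of bridges form a union of nondegenerate intervals. The \emph{samples} on the side are the points $\lambda^{kj}p_0$, with $j\in\ZZ$, that are below $\lambda^{-2k}$.

If a sample $p$ is the end of a lobe, then so is $\lambda^kp$. Hence the samples that are ends of lobes are exactly those in $(p^*,\lambda^{-2k})$. Call a sample $p$ \emph{good} if $[p,\lambda^kp]$ contains a cut point, and \emph{bad} otherwise. Each end of a box contains at most one good sample. Call a box \emph{full} if each of its two ends contains a good sample that is the end of a bridge.

\begin{lem}\label{l:count}
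Let $G$ be the number of good samples and $B$ the number of full boxes. Then $B\leq n+O(1)$ and $G\leq n+B+O(1)$. There are $O(1/\eps)$ bad samples at positions at least $\eps$.
\end{lem}

\begin{proof}
From each box containing a bridge that ends at a sample, choose one such bridge. Suppose $B_1$ bridges are chosen, and that $B_2$ samples are ends of lobes. Then $B\leq B_1$ and $G\leq B_1+B_2+B$. So for the first two claims it suffices to show that $B_1+B_2\leq n+O(1)$.

Consecutive chosen bridges in a parallel class cobound a quadrilateral. By Lemma~\ref{l:classes} there are $B_1-O(1)$ of these. None is a rectangle, because the chosen bridges lie in different boxes. Discard the $O(1)$ quadrilaterals having a horizontal edge that contains the position $\lambda^{-k}$ or $\lambda^{-2k}$. By Lemma~\ref{l:classes}, an arc inside a remaining quadrilateral either crosses it or is a lobe. So the remaining quadrilaterals are distinct complementary components of the chosen bridges.

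A horizontal edge that meets $(p^*,\lambda^{-2k})$ must extend to $\lambda^{-2k}$, since its endpoints are ends of bridges. So the remaining quadrilaterals are disjoint from the bigons cut off by lobes ending at samples. These $B_2$ bigons contain exactly one sample each, so they are not nested, and hence they are disjoint. Each of these $B_1+B_2-O(1)$ disks contains a $1$-pronged point. There are at most $n$ such points, as required.

Now let $p$ be a bad sample. The arcs at $p$ and $\lambda^kp$ lie in one box, so they have equal length. Thus $f^k$ does not take the first to the second, and so the other end of the first is not below $\lambda^{-k}$. The box therefore matches $[p,\lambda^kp]$ with an interval within $O(\eps)$ of a tip of $U$. For different bad samples these intervals have disjoint interiors, and each has length at least $\eps p$. So the positions of the bad samples sum to $O(1)$, which gives the last claim.
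\end{proof}

\begin{prop}\label{p:tight}
For large $n$ the following hold.
\begin{enumerate}[(a)]
\item We have $\lambda^n\asymp1/\eps$.
\item The horizontal separatrices fixed by $f^M$ form a single $f$-orbit. If there are $k$ of them, based at an orbit $X$ of $\ell$ points, then $2g-2\leq k-\ell$. Equality holds if $f^M$ has no fixed point outside $X$.
\item There is a bad sample at position at least $c\eps$, where $c>0$ depends only on $g$.
\item For each constant $J$, there is a bridge with both ends below $\lambda^{-J}$ and one end below $\lambda^{-n+o(n)}$.
\end{enumerate}
\end{prop}

\begin{proof}
An orbit of $k$ separatrices has $2k$ sides, so there are $2\nu t+O(1)$ samples at positions at least $\lambda^{-t}$. Taking $\lambda^{-t}=\eps$, Lemma~\ref{l:count} and \eqref{short} give
\[
\frac{2\nu\log(1/\eps)-O(1)}{\eps}\leq G\leq2n+O(1)\leq\frac{2\log(1/\eps)+O(1)}{\eps}.
\]
So $\nu=2$ is impossible, and $n\eps=\log(1/\eps)+O(1)$. This proves (a) and the first claim of (b). The points of $X$ contribute $\ell-k$ to the Lefschetz number of $f^M$, and every other fixed point contributes $1$. This completes (b).

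For a suitable $t=n+O(1)$ there are more than $G$ samples at positions at least $\lambda^{-t}$. One of them is bad, so (c) follows from (a).

The displayed inequalities also give $1/\eps=o(n)$ and $G=2n-o(n)$. So there are $n-o(n)$ full boxes. Only $O(1)$ ends of boxes both contain a sample and reach position $\lambda^{-J}$. Discarding these boxes leaves $2n-o(n)$ samples whose arcs are bridges with both ends below $\lambda^{-J}$. One of these samples is below $\lambda^{-n+o(n)}$, proving (d).
\end{proof}

\section{Rigidity of nearly minimal maps}\label{s:rigid}

Label the horizontal separatrices at $X$ as $U_i$, for $i\in\ZZ/k$, so that $f(U_i)=U_{i+1}$. Turning counterclockwise from $U_i$ about its base, we meet a vertical separatrix $V_i$ and then a horizontal separatrix $U_{i+\rho}$. The residue $\rho$ does not depend on $i$, and
\begin{equation}\label{rho}
\ell=\gcd(\rho,k).
\end{equation}

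\subsection{Finding the tube}

\begin{lem}\label{l:band}
There is a constant $J_0\geq2k$ with the following property. If both ends of a bridge $\gamma$ are below $\lambda^{-J_0}$, then $\gamma$ joins an upper side to a lower side and is parallel to $f^k\gamma$.
\end{lem}

\begin{proof}
The arcs $\gamma_i=f^{ki}\gamma$ with $0\leq i\leq J_0/k$ are bridges. By Lemma~\ref{l:classes}, if $J_0$ is large then $\gamma_i$ and $\gamma_j$ cobound a quadrilateral for some $i<j$. If both ends of $\gamma$ were on one side, the ends of these two parallel arcs would be nested. They are not, since $f^k$ moves both ends outward. So the ends of $\gamma$ are on different sides, and position increases from $\gamma_i$ to $\gamma_j$ along both horizontal edges. The boundary orientation runs outward on upper sides and inward on lower sides, so there is one side of each type. The arc $\gamma_{i+1}$ crosses the quadrilateral, so it is parallel to $\gamma_i$. Now apply $f^{-ki}$.
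\end{proof}

A \emph{homoclinic point} is a point $z\notin X$ of some $U_i\cap V_j$. Let $u(z)$ and $v(z)$ be its distances from the bases along $U_i$ and $V_j$. Its \emph{weight} $u(z)v(z)$ is $f$-invariant. Compact horizontal and vertical segments meet in finite sets, so only finitely many homoclinic orbits have weight less than a given bound. Let $A_0>0$ be the least weight.

\begin{lem}\label{l:few}
A nonsingular vertical segment of length $O(\eps A_0)$ meets $U$ in $O(1)$ points. There are $O(1)$ homoclinic orbits of weight at most $2A_0$.
\end{lem}

\begin{proof}
Consider an immersed rectangle $[0,p]\times[0,h]$ with its corner $(0,0)$ in $X$ and one edge along a side, where $p\leq1$ and $h\leq A_0/3$. Call it \emph{clean} if it contains no other point of $X$ and no other singular point. Then $U$ does not meet a clean rectangle at positive height. Otherwise we could follow $U$ across to the edge $\{0\}\times[0,h]$, and find a homoclinic point of weight at most $2h<A_0$.

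Let $p\geq c\eps$ be the bad sample from Proposition~\ref{p:tight}(c). We claim that its side carries a clean rectangle $[0,p]\times[0,A_0/3]$. If not, raise the height from zero until a singular point or a point of $X$ first appears, over a position $p'\leq p$. By the previous paragraph, the vertical segment from $p'$ to that point does not cross $U$. Neither do its images under positive powers of $f^k$. So every $\lambda^{kj}p'<1$ with $j\geq0$ is a cut point. This contradicts the badness of $p$.

Applying powers of $f$, we find a clean rectangle $[0,1]\times[0,h]$ with $h\asymp\eps A_0$ on every upper side or on every lower side. So along a vertical leaf, each crossing with $U$ is preceded or followed by a segment of length $h$ without crossings. This gives the first statement. The second follows, because every homoclinic orbit of weight at most $2A_0$ has a point $z\in V_0\cap U$ with $2A_0\leq v(z)<2\lambda^kA_0$.
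\end{proof}

The next lemma uses $g\geq2$ a second time.

\begin{lem}\label{l:balanced}
There is a bridge whose ends are both below $\lambda^{-n+o(n)}$ and have positions in ratio $\lambda^{O(1)}$.
\end{lem}

\begin{proof}
By Lemma~\ref{l:few} there is an $A$ with $\lambda^kA_0\leq A\leq\lambda^{O(1)}A_0$ such that no weight lies in $(A,\lambda^{J_0+k+1}A]$. Call a homoclinic point \emph{light} if its weight is at most $A$. We claim that the light points of $V_0$ do not all lie on one horizontal separatrix.

Suppose instead that, for some $h$, all light points of each $V_i$ lie on $U_{i+h}$. Let $a_i$ be the segment of $V_i$ from its base to its first return to $U$. Some point of $V_i$ of weight $A_0$ has position in $(\lambda^{-k},1]$, so $a_i$ has length less than $\lambda^kA_0$. Its end is therefore light, and lies on $U_{i+h}$ at a position greater than $\lambda^{-k}$. By Proposition~\ref{p:tight}(d) and Lemma~\ref{l:band}, there is a bridge from an upper side to a lower side with both ends below $\lambda^{-J_0}$. Its images under $f^0,\dots,f^{k-1}$ give, for some $s$, an arc $b_i$ from the upper side of each $U_i$ to the lower side of $U_{i+s}$. These arcs have their ends below $\lambda^{-k}$.

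Collapse each component of $U$ to a point. The $a_i$ and $b_i$ then form a graph in $S$ with $\ell$ vertices and $2k$ edges. Counterclockwise around a vertex we meet
\[
\text{end of }b_{i-s},\quad \text{end of }a_{i-h},\quad\text{start of }b_i,\quad\text{start of }a_i,
\]
and then the same with $i+\rho$ in place of $i$. So a boundary circle of a regular neighborhood runs along
\[
b_i,\quad \overline{a_{i+s-h}},\quad\overline{b_{i-h+\rho}},\quad a_{i-h+\rho},\quad b_{i+\rho},\quad\dots
\]
By \eqref{rho} there are $\ell$ such circles. Hence $2-2g\leq\ell-2k+\ell$. With Proposition~\ref{p:tight}(b) this gives $2g-2\geq2(k-\ell)\geq2(2g-2)$, a contradiction. The claim follows.

So there are consecutive light points $z,z'$ of $V_0$ on different horizontal separatrices. They satisfy $v(z)<v(z')\leq\lambda^kv(z)$. Apply a power of $f$ so that $\lambda^{-J_0-1}\leq A/v(z)<\lambda^{-J_0}$. Then $z$ and $z'$ have positions between $\lambda^{-O(1)}$ and $\lambda^{-J_0}$, while any homoclinic point between them has position greater than $1$. So $[z,z']$ is a bridge. By Lemma~\ref{l:band} it cobounds a quadrilateral $Q_0$ with its image under $f^k$.

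By Proposition~\ref{p:tight}(d), choose a bridge $\gamma$ with both ends below those of $[z,z']$, and one end below $\lambda^{-n+o(n)}$. The horizontal edges of $Q_0$ meet every $f$-orbit of points on upper or lower sides. Take the least $j\geq0$ for which an end of $f^j\gamma$ lies on one of these edges. Then $f^j\gamma$ is a bridge inside $Q_0$. Any arc with both ends on one edge of $Q_0$ is a lobe, so $f^j\gamma$ crosses $Q_0$. Hence the positions of its ends, and those of $\gamma$, are in ratio $\lambda^{O(1)}$.
\end{proof}

\begin{prop}\label{p:tube}
After rescaling horizontal lengths, relabeling, and possibly reversing the orientation of $S$, there are a tube $\mT$ and an orientation-preserving local isometry $\iota\from\mT\to S\setminus X$ with $\iota F=f\iota$. It identifies the strands with the separatrices $U_i$, preserving positions. Moreover:
\begin{enumerate}[(a)]
\item There is an $n'=n-o(n)$ such that $\iota$ is injective on the union of the pieces with any $n'$ consecutive indices. Vertical segments in pieces of index $j$ meet $U(\lambda^{j+n'})$ only at their ends.
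\item The tube has a spiral with $\Delta=O(1)$. Its translates map onto the separatrices $V_i$, and descend toward $X$. All points of $Z$ have weight at most $2A_0$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\gamma$ be the bridge of Lemma~\ref{l:balanced}, and $Q$ the quadrilateral between $\gamma$ and $f^k\gamma$. The images $f^jQ$ with $j\geq0$ are quadrilaterals in $S_U$ until an edge reaches position $1$. This gives at least $n-o(n)$ quadrilaterals. Their horizontal edges do not overlap, so their interiors are disjoint. The two vertical edges of $Q$ have different lengths, so $Q$ contains a $1$-pronged point. There are at most $n$ such points in $S$, so $Q$ contains exactly one. It therefore contains one $3$-pronged point and no other singular point.

The three vertical rays from the $3$-pronged point end on horizontal edges of $Q$. They cannot all end on one edge, since they would then cut off two disjoint bigons. So two of them end on one edge, cutting off a bigon around the $1$-pronged point, and the third ends on the other edge. Choose the orientation and labels so that the first two end on the upper side of $U_0$. Let the third end on $U_s$.

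Cut the abstract union of the $f^jQ$, for $j\in\ZZ$, along these tripods. This leaves rectangles and folds, glued as in Definition~\ref{d:tube}. Suppose lengths are scaled so that the third ray ends at position $1$, and let the other two end at $a<b$. The top and bottom of a rectangle have equal length, so $\lambda^ka-b=\lambda^k-1$. Thus $b=1+\tau$ and $a=1+\lambda^{-k}\tau$ for some $\tau>0$. The relation between $h_l$, $h_r$ and $h_t$ holds for the same reason. So we have a tube, and (a) holds.

Statement (b) is unaffected by rescaling, so we prove it in the original scale. Take a point $z$ of weight $A_0$ at position $\frac12+o(1)$. The vertical segment $[z,f^kz]$ has length $O(\eps A_0)$, so by Lemma~\ref{l:few} it is a concatenation of $O(1)$ arcs. The quadrilaterals $f^jQ$ in $S_U$ cover all sides between positions $\frac14$ and $\frac34$, and an arc in one of them changes position by a factor $\lambda^{O(1)}$. So the segment stays in these quadrilaterals, and it lifts to a segment from $z$ to $F^kz$ in $\mT$. Its crossings with strands have weight $(1+o(1))A_0$. The $F^k$-translates of the lift form a leaf that maps onto some $V_i$. This leaf is a spiral, since $V_i$ has period exactly $k$. It descends from $z$ to $F^kz$, which is the direction toward $X$.
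\end{proof}

\subsection{Closing the tube}

\begin{proof}[Proof of Theorem~\ref{t:rigid}]
We use the notation of \S\ref{s:tubes} for the tube and spiral of Proposition~\ref{p:tube}. This defines $d$, $e$ and $q$, which are $O(1)$. By Lemma~\ref{l:spiral}(c) and (d), we have $\tau\asymp\eps$ and $\alpha+\beta\asymp\eps$.

\smallskip
\emph{Step 1: the return of $\sigma_0$.} By Lemma~\ref{l:spiral}(e), the ray from $\sigma_0$ along its left leg runs beside $V^-$ at distance $\alpha$. The leaf $\iota V^-$ descends to a point of $X$. So in $S$ the ray arrives at the upper side of the adjacent horizontal separatrix, at position $\alpha$. Likewise, the ray along the right leg arrives at the lower side of the horizontal separatrix adjacent to $\iota V^+$, at position $\beta$. Neither ray meets $U(\sqrt\eps)$ earlier. Otherwise we could follow that horizontal separatrix across to $\iota V^\pm$, and find a homoclinic point of weight at most $2\sqrt\eps\,v(z^\pm)<A_0$.

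One of $\alpha,\beta$ is comparable to $\eps$. Near that position, both sides of every strand are covered by pieces of index $j$ with $\lambda^j\asymp\eps$. By Propositions~\ref{p:tight}(a) and~\ref{p:tube}(a), the maximal vertical segments in these pieces run from $U(\sqrt\eps)$ to a singular point or to their first return to $U(\sqrt\eps)$. So the corresponding ray from $\iota\sigma_0$ is a leg of a tripod. That is,
\[
\iota\sigma_0=\iota\sigma_{-N}\quad\text{for some $N$ with }\lambda^{-N}\asymp\eps .
\]
In particular $N=n+o(n)$.

The three vertical rays from this point first meet $U(\sqrt\eps)$ at the ends of the legs of $\sigma_{-N}$. Only the top leg ends on a lower side. So the right ray of $\sigma_0$ is the top leg of $\sigma_{-N}$. By cyclic order, the left ray of $\sigma_0$ is the right leg of $\sigma_{-N}$. Hence
\begin{equation}\label{ab}
\beta=\lambda^{-N},\qquad\alpha=\lambda^{-N}(1+\tau).
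\end{equation}
Also $\iota V^-=V_{-N}$ and $\iota V^+=V_{s-N-\rho}$. With $y$ as in Lemma~\ref{l:spiral}(b), this gives $\rho\equiv y+s\pmod k$. By \eqref{rho}, $\ell=d\gcd(e,q)$.

\smallskip
\emph{Step 2: descent.} Follow a vertical ray in $S$ from position $p$ on $U_i$, in either direction, and lift it to $\mT$ for as long as possible. We claim that one of the following happens.
\begin{enumerate}[(i)]
\item The whole ray lifts, either continuing forever or ending at a singular point of $\mT$.
\item The lift descends along a translate of the spiral. The ray then lies on some $V_j$ with $j\equiv i-N\pmod d$.
\item The ray lifts until it arrives at some $U_j$ with $j\equiv i-N\pmod d$, at a position less than $p/2$.
\end{enumerate}
Indeed, a lift that ascends forever crosses infinitely many rectangles of height bounded below, which is case (i). Outside cases (i) and (ii), the lift therefore descends inside a strip from a position at most $\lambda^kp$, possibly after ascending and passing through a fold. Its distance from both edges of the strip is then $O(\eps p)$. Lemma~\ref{l:spiral}(e) and Step 1 give (iii).

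Case (iii) cannot repeat indefinitely along a compact vertical segment, because such a segment meets $U(p)$ in a finite set. We use this twice.

First, let $x\notin X$ be periodic. A vertical separatrix of $x$ meets some $U_i$; follow it from there back toward $x$. Case (ii) cannot occur, since no $V_j$ contains $x$. So we eventually reach $x$ along a lifted segment, and $x\in\iota(\mT)$. By Proposition~\ref{p:tube}(a), every periodic point outside $X$ has period at least $n-o(n)$.

Second, $V_1$ meets $U_0$; follow it from there toward its base. Case (i) cannot occur, since $\iota(\mT)$ misses $X$. So we reach case (ii) after finitely many instances of (iii). Thus $1$ is congruent to a multiple of $N$ modulo $d$, and $\gcd(N,d)=1$.

\smallskip
\emph{Step 3: counting.} By Step 2, $f^M$ has no fixed point outside $X$. Proposition~\ref{p:tight}(b) gives
\[
2g-2=k-\ell=d\,(q-\gcd(e,q)).
\]
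The last factor is even by Lemma~\ref{l:spiral}(a), so $d$ divides $g-1$.

Also by Step 2, the singular points outside $X$ are the orbits of $\iota\pi_0$ and $\iota\sigma_0$. The size of the second orbit divides $N$ and is at least $n-o(n)$, so it equals $N$. Let $m$ be the size of the first. Formula \eqref{GB} reads $m-N+2\ell-k=2\ell-2k$, so $N=m+k$. Apart from the $m$ one-pronged points there are only $o(n)$ punctures, and these form an invariant set. That set is empty or equal to $X$, so $m\in\{n,n-\ell\}$. In either case $n\equiv N\pmod d$, so $\gcd(n,d)=1$. This proves (a) and (b).

Finally, substituting \eqref{ab} into the first equation of Lemma~\ref{l:spiral}(d) gives $\tau=2/(\lambda^m-1)$. The second equation then becomes the equation in (c). The stated properties of the $j_i$ follow from Lemma~\ref{l:spiral}(c).
\end{proof}

\section{Minimal stretch factors}\label{s:minimal}

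\begin{proof}[Proof of Theorems~\ref{t:minimal} and~\ref{t:principal}]
Let $d_*$ be the largest divisor of $g-1$ coprime to $n$, and let $\lambda_*$ be the corresponding root of \eqref{poly}. By Proposition~\ref{p:example}, $\delta_{g,n}\leq\lambda_*$.

Let $f$ be a pseudo-Anosov map of $S_{g,n}$ with stretch factor $\lambda\leq\lambda_*$. Then $\eps\lambda^n\leq2/d_*+o(1)$, so Theorem~\ref{t:rigid} applies. By part (a), $d\leq d_*$. The $j_i$ sum to zero, so $\sum_i\lambda^{j_i}\geq eq$. Part (c) then gives
\[
\eps\lambda^n\geq\frac{2eq}{k}-o(1)=\frac{2e}{d}-o(1).
\]
For large $n$ this forces $e=1$ and $d=d_*$. Hence $\ell=d$ and $k=2g-2+d$, and $q$ is odd.

The numbers $j_i/d$ are now $q$ distinct integers with sum zero. List them in decreasing order and subtract $\frac{q-1}2,\frac{q-3}2,\dots,-\frac{q-1}2$ term by term. The differences are nonincreasing and sum to zero, so the first list majorizes the second. By convexity,
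\[
\sum_{i=0}^{q-1}\lambda^{j_i}\geq\sum_{|i|<q/2}\lambda^{di}=\lambda^{1-g}\,\frac{\lambda^k-1}{\lambda^d-1}.
\]
Theorem~\ref{t:rigid}(c) therefore yields
\[
4\sinh\frac{d\eps}{2}\,\sinh\frac{m\eps}{2}\,\cosh\frac{(m+k)\eps}{2}\geq1 .
\]
The left side is strictly increasing in both $\eps$ and $m$. By \eqref{sinh}, it equals $1$ when $\eps=\log\lambda_*$ and $m=n$. Since $\lambda\leq\lambda_*$ and $m\leq n$, we conclude that $\lambda=\lambda_*$ and $m=n$. This proves Theorem~\ref{t:minimal}.

Theorem~\ref{t:rigid}(b) now gives the singularities listed in Theorem~\ref{t:principal}. The third orbit is $3$-pronged exactly when $d=g-1$, that is, when $n$ is coprime to $g-1$.
\end{proof}

\end{document}
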